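# The Loewner equation of near-critical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Garban, Pete and Schramm that the scaling limit $\gamma$ of the near-critical percolation interface has a driving function satisfying $dW_t=\sqrt6\,dB_t+c\lambda\,|d\gamma_t|^{3/4}dt^{1/2}$. We construct the singular drift. We also show that the equation has a unique strong solution among processes whose drift has total variation that is Hölder continuous with exponent above $1/2$.

## 1. Introduction

Consider site percolation on the triangular lattice of mesh $\eta$, drawn as a colouring of hexagons, with parameter
$$p_\eta=\tfrac12+(\lambda+o(1))\,r(\eta),\qquad r(\eta)=\eta^2/\alpha_4(\eta,1).$$
Here $\alpha_4(\eta,1)$ is the critical alternating four-arm probability from a site to distance $1$. At $p=1/2$ the exploration path converges to SLE$_6$ [S]. Makarov and Smirnov [MS] proposed describing off-critical limits as Loewner evolutions with a drift, called massive SLEs.

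**Previous results.** Nolin and Werner [NW] proved that subsequential limits for $\lambda\ne0$ are singular with respect to SLE$_6$. Garban, Pete and Schramm constructed the pivotal measure [GPS13] and the near-critical quad-crossing limit [GPS18]. Yao [Y] recently proved that the loop ensemble and the exploration path in a disc converge, and left the equation of the limiting curve open. Section 13.3 of [GPS18] conjectures that this equation is
$$dW_t=\sqrt6\,dB_t+c\lambda\,|d\gamma_t|^{3/4}\,dt^{1/2},$$
and notes that even making sense of it is a challenging problem.

Massive interfaces have been analysed in other models, including loop-erased walk [MS, CW], the Ising model [F] and the FK-Ising model [O]. Those curves are locally absolutely continuous with respect to SLE. By [NW], no such description is possible for percolation.

**Setting.** Let $\Omega=\mathbb H$ and $\varphi=\mathrm{id}$, or let $\varphi$ map $\mathbb H$ conformally onto a bounded domain $\Omega$ with $C^2$ boundary. In both cases $\varphi'$ is bounded. For a continuous driving function $W$ with $W_0=0$, put
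$$\partial_tg_t=\frac2{g_t-W_t},\qquad Z_t=g_t-W_t,\qquad f_t=Z_t^{-1},\qquad F_t=\varphi\circ f_t .$$
The curve in $\overline\Omega$, when it exists, is $\gamma_t=\lim_{y\downarrow0}F_t(iy)$.

Call $W$ **admissible** if $W=\sqrt6B+A$, where:

- $B$ is an $(\mathcal F_t)$-Brownian motion;
- $A$ is continuous, adapted and of finite variation, with $A_0=0$;
- the total variation process $|A|$ is locally $\alpha$-Hölder for some constant $\alpha>1/2$.

**Theorem A (the drift).** *If $W$ is admissible, then almost surely its Loewner chain is generated by a curve, and*
$$\Theta_t=\lim_{y\downarrow0}\Theta^y_t,\qquad \Theta^y_t=y^{-1/4}\int_0^t|F_s'(iy)|^{3/4}ds,$$
*exists for all $t$ and is continuous and nondecreasing. For an absolute constant $c_1\in(0,\infty)$, in probability,*
$$\int_0^t|d\gamma_s|^{3/4}ds^{1/2}:=\lim_{\delta\downarrow0}\frac1\delta\int_0^t|\gamma_{s+\delta}-\gamma_s|^{3/4}\,\delta^{1/2}\,ds=c_1\Theta_t .$$

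The integral is thus the limit of Riemann sums of step $\delta$, averaged over the position of the grid. This is regularization in the sense of Russo and Vallois [RV].

**Theorem B (well-posedness).** *For every $\mu\in\mathbb R$, the equation*
$$W_t=\sqrt6\,B_t+\mu\int_0^t|d\gamma_s|^{3/4}ds^{1/2}\tag{1}$$
*has an admissible solution adapted to the filtration of $B$. Admissible solutions are pathwise unique and unique in law.*

Now let $\Omega_\eta=\varphi_\eta(\mathbb H)$ be simply connected unions of hexagons, with $\varphi_\eta$ conformal and $\varphi_\eta\to\varphi$ uniformly. Colour the boundary hexagons along $\varphi_\eta(\mathbb R_-)$ open and those along $\varphi_\eta(\mathbb R_+)$ closed.

**Theorem C (the conjecture).** *There is an absolute constant $c\in(0,\infty)$ with the following property. For every $\lambda\neq0$, the exploration path and its driving function converge in law, locally uniformly in capacity time, to the admissible solution of (1) with $\mu=c\lambda$.*

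The proof does not use the near-critical limits of [GPS18] or [Y], so it also gives an independent proof that the interface converges. We do not compute $c$.

**Method.** Under the biased exploration, Cardy's observable is a submartingale. This forces $W=\sqrt6B+A$ with $A$ monotone. A linear response estimate, uniform over rough domains, expresses the increments of $A$ through local functionals of the curve. An ergodic theorem shows that all such functionals integrate to multiples of $\Theta$. Uniqueness follows from a contraction in total variation. The definition of $\Theta$ is modelled on the natural parametrization of Lawler and Sheffield [LS], and Lemma 2(b) plays the role of Krylov's estimate for SDEs with singular drift.

**Notation.** Write $w=x+iy$ and $D_r=\{w\in\mathbb H:|w|<r\}$. Integrals over planar sets are with respect to area. Put
$$\psi_{s,h}(w)=F_s(hw),\qquad \rho_s(h)=|\psi_{s,h}'(i)|,\qquad J_s=|F_s'|^{3/4}.$$
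We use Koebe's theorems, including $|\psi''/\psi'|\le3/y$ for univalent $\psi$ on $\mathbb H$. If $M=\max(\sqrt t,\sup_{[0,t]}|W|)$, the hull at time $t$ lies in $\overline{D}_{4M}$ and $|g_t(z)-z|\le12M$; see [L].

## 2. Estimates for admissible processes

We may assume $\alpha<1$. Fix $\beta\in(1-\alpha,\frac12)$ and define $\nu\in(0,\frac12)$ by $2\nu=1-(1-\alpha)/\beta$. A stopping time $T\le L$ is **localizing** if, on $[0,T]$, the $\alpha$-Hölder constant of $|A|$ and the $\beta$-Hölder constant of $B$ are at most $L$. There are localizing times tending to infinity. Constants in this section depend on the process only through $\alpha,\beta,L$.

By Itô's formula, $|g_t'(z)|^qV(Z_t(z))$ has drift $|g_t'|^q(\mathcal L_qV\,dt-\partial_xV\,dA)$, where
$$\mathcal L_q=3\partial_x^2+\frac{2x}{|w|^2}\partial_x-\frac{2y}{|w|^2}\partial_y-2q\operatorname{Re}w^{-2}.$$
With $\vartheta=\arg w$,
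$$\mathcal L_q(y^a|w|^b)=y^a|w|^{b-2}\big[(3b^2-b-2a-2q)\cos^2\vartheta+(b-2a+2q)\sin^2\vartheta\big].\tag{2}$$
Set
$$G(w)=y^{3/4}|w|^{-1},\qquad U(w)=y^{1/7}|w|^{-1/6}.$$
Then $\mathcal L_{5/4}G=0$ and $\mathcal L_0U\le-\frac1{28}|w|^{-2}U$. Expressions involving $Z_t(z)$ are always restricted to times before $z$ is swallowed.

**Lemma 1.** *Let $T$ be localizing, let $V>0$ be smooth on $\mathbb H$, and let $k\ge0$ be continuous. Suppose that on each bounded set there are $C_0,c_0>0$ with*
$$|\partial_xV|\le C_0V/|w|,\qquad \mathcal L_qV\le-k-c_0|w|^{\nu-2}V .$$
*Then for $z$ in a bounded set there is a nonnegative supermartingale $N$ with $N_0=V(z)$ and*
$$|g_t'(z)|^qV(Z_t(z))+\int_0^t|g_s'(z)|^qk(Z_s(z))\,ds\le CN_t\qquad(t\le T).$$
*The constant $C$ depends on $V$ and $k$ only through $C_0,c_0$.*

*Proof.* The process $Z=Z(z)$ is bounded up to time $T$. Define $s_0=0$ and $s_{j+1}=s_j+\tau_j$, where $\tau_j=c|Z_{s_j}|^{1/\beta}$ and $c$ is small. Since $dZ=2\,dt/Z-dW$, the modulus $|Z|$ changes by at most a factor $2$ on $[s_j,s_{j+1}]$. This interval therefore contributes at most
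$$2L\tau_j^\alpha/|Z_{s_j}|=C\tau_j|Z_{s_j}|^{2\nu-2}$$
to $\int d|A|/|Z|$. A final incomplete interval contributes at most $C|Z_{s_j}|^{\alpha/\beta-1}\le C$. Hence
$$C_0\int_0^t\frac{d|A|_s}{|Z_s|}\le C+C\int_0^t|Z_s|^{2\nu-2}ds\le C'+c_0\int_0^t|Z_s|^{\nu-2}ds .$$
So $e_t=\exp\big(c_0\int_0^t|Z|^{\nu-2}ds-C_0\int_0^td|A|/|Z|\big)$ is at least $e^{-C'}$. By Itô's formula,
$$N_t=e_t|g_t'|^qV(Z_t)+\int_0^te_s|g_s'|^qk(Z_s)\,ds$$
is a nonnegative local supermartingale. Stopped at $T$ or at the swallowing time, it is a supermartingale. ∎

**Lemma 2.** *Let $T$ be localizing, $h\le1$, and $z$ in a bounded set. Then:*

*(a)* $\mathbb P\big(\sup_{t\le T}U(Z_t(z))>a\big)\le CU(z)/a$ *for all $a>0$;*

*(b)* $\mathbb E\int_0^T|g_t'(z)|^{5/4}\,\mathbf 1\{|Z_t(z)-ih|<h/2\}\,dt\le Ch^{9/4}G(z)$;

*(c)* $\mathbb E\int_0^Tds\int_{D_R}|\psi_{s,h}'|^{3/4}y^{-2/3}\le C_Rh$. *In particular,* $\mathbb E\int_0^T\rho_s(h)^{3/4}ds\le Ch$.

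*Proof.* For (a), use Lemma 1 with $q=0$ and $V=U$, and the maximal inequality.

Now let $q=5/4$. Put $\theta(u)=u^{1/12}/(1+u^{1/12})$ and
$$V_1=G\cdot\big(1+y^\nu+|w|^\nu+\theta(y/h)\big).$$
By (2),
$$\mathcal L_{5/4}\big(G(y^\nu+|w|^\nu)\big)=G|w|^{\nu-2}\big[-2\nu\sin^\nu\vartheta+(3\nu^2-7\nu)\cos^2\vartheta+\nu\sin^2\vartheta\big]\le-\nu G|w|^{\nu-2}.$$
Moreover,
$$\mathcal L_{5/4}\big(G\,\theta(y/h)\big)=-\frac{2G}{|w|^2}\,\frac yh\,\theta'\Big(\frac yh\Big)\le-k_1,\qquad k_1:=\frac{G}{24|w|^2}\min\Big(\frac yh,\frac hy\Big)^{1/12}.$$
On bounded sets $V_1\le CG$, and $k_1\ge ch^{-9/4}$ when $|w-ih|<h/2$. Lemma 1 gives (b).

For (c), let $P=y^{-2/3}(1+|w|^{-2})^{-1/4}$ and $P_h(w)=h^{-1/4}P(w/h)$. The radial factor has logarithmic derivative $b(r)=1/(2+2r^2)$ with respect to $\log r$. Formula (2) applies with $b=b(|w|)\in(0,\frac12]$ and an extra term $3rb'(r)\cos^2\vartheta\le0$ in the bracket. Thus
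$$|w|^2\mathcal L_{5/4}P_h\le\big(-\tfrac{11}{12}+6\sin^2\vartheta\big)P_h .$$
Also $P\sin^2\vartheta\le G\min(y^{1/12},y^{-5/12})$, so $P_h\sin^2\vartheta\le24|w|^2k_1$. Lemma 1 therefore applies to $V=P_h+144V_1$ and $k=\frac12P_h/|w|^2$, uniformly in $h$.

For $s\le T$ the sets $f_s(D_{Rh})$ lie in a fixed $D_{R'}$, and
$$\int_{D_{Rh}}J_s\,k\le\int_{D_{R'}}|\varphi'|^{3/4}|g_s'|^{5/4}\,k(Z_s).$$
Since $\int_{D_{R'}}V\le C$, we get $\mathbb E\int_0^Tds\int_{D_{Rh}}J_sk\le C$. On $D_{Rh}$ we have $k\ge c_Rh^{-9/4}(y/h)^{-2/3}$, and rescaling gives the first claim of (c). The second follows by Koebe's theorem. ∎

**Lemma 3.** *Put $\mathcal A_s=\int_{D_1}|F_s'|^2U^{1/2}$. Suppose $W$ is any continuous process that is bounded up to a bounded time $T$ and satisfies Lemma 2(a). Then $\mathbb E\sup_{s\le T}\mathcal A_s<\infty$. Moreover, for $h\le\frac12$, $r\le1$ and any function $a\ge0$,*
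$$\rho_s(h)\le C\mathcal A_s^{1/2}h^{1/168},\tag{3}$$
$$\int_{D_r}a^{3/8}\,\frac Gy\le Cr^{1/224}\Big(\int_{D_1}a\,U^{1/2}\Big)^{3/8}.\tag{4}$$

*Proof.* A change of variables gives $\mathcal A_s\le C\int_{D_{R'}}U(Z_s)^{1/2}$. By Lemma 2(a), $\mathbb E\sup_sU(Z_s(z))^{1/2}\le CU(z)^{1/2}$, which is integrable on $D_{R'}$.

Restricting the integral defining $\mathcal A_s$ to $|w-ih|<h/2$ gives (3). Hölder's inequality gives (4), because
$$\int_{D_r}(G/y)^{8/5}U^{-3/10}=\int_{D_r}y^{-31/70}|w|^{-31/20}=Cr^{1/140}.\qquad∎$$

For admissible $W$, (3) shows that $F_s(iy)$ and $f_s(iy)$ converge as $y\downarrow0$, locally uniformly in $s$. So the chain is generated by a curve [RS, Theorem 4.1].

## 3. The drift functional

Let $H(w)=y^{-1/12}|w|^{1/3}$.

**Proposition 4.** *Let $W$ be admissible. Almost surely there is a continuous nondecreasing $\Theta$ such that, for all $t$ and locally uniformly in $w\in\mathbb H$,*
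$$h^{-1}\int_0^t|\psi_{s,h}'(w)|^{3/4}ds\longrightarrow H(w)\,\Theta_t\qquad(h\downarrow0).$$

*Proof.* Put $m_t=\int_0^tJ_s\,ds$, so that the left side is $h^{-1/4}m_t(hw)$. The Loewner equation and Itô's formula give $dJ=\partial_xJ\,dW+\mathcal L^\dagger J\,dt$, where
$$\mathcal L^\dagger=3\partial_x^2-\frac{2x}{|w|^2}\partial_x+\frac{2y}{|w|^2}\partial_y+\frac32\operatorname{Re}w^{-2}.$$
Hence $\mathcal L^\dagger m_t=J_t-J_0-\int_0^t\partial_xJ_s\,dW_s$.

Let $\chi$ be smooth, compactly supported in the unit disc, and equal to $1$ near $0$. We claim that for every localizing $T$,
$$\int_{D_1}G\,\sup_{t\le T}|\mathcal L^\dagger(\chi m_t)|<\infty\quad\text{a.s.}\tag{5}$$
We use $|\partial_xJ|\le CJ/y$ and treat three kinds of terms.

- The sets $F_t(D_2)$, $t\le T$, are uniformly bounded. So $GJ_t\le C/|w|$ on $D_1$, which is integrable.
- The $dA$ term and the terms containing derivatives of $\chi$ contribute at most $C\int_0^T\big(\int_{D_1}J_sG/y\big)(ds+d|A|_s)$. This is finite by Lemma 3.
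- By the Burkholder–Davis–Gundy and Jensen inequalities, the supremum of the $dB$ term has mean at most $Cy^{-1}a^{3/8}$, where $a=\mathbb E\int_0^T|F_s'|^2ds$. Its integral against $G$ is finite by Lemma 3.

This proves (5).

In the coordinates $w=e^\ell(u+i)$, a direct computation gives
$$\mathcal L^\dagger(Hv)=H\Big(3\partial_x^2+\frac{2y}{|w|^2}\partial_y\Big)v=\frac{2H}{|w|^2}(\partial_\ell+\mathcal P)v,\qquad \mathcal P=\tfrac32(1+u^2)\partial_u^2-u\,\partial_u.\tag{6}$$
The diffusion generated by $\mathcal P$ is nonexplosive and positive recurrent, with invariant law $\pi(du)\propto(1+u^2)^{-4/3}du$. Its semigroup $Q_\tau$ is a contraction on $L^1(\pi)$, and $Q_\tau v\to\pi(v)$ in $L^1(\pi)$ as $\tau\to\infty$.

Take $v=\chi m_t/H$ and $\Sigma=(\partial_\ell+\mathcal P)v$. Changing variables,
$$\Sigma\,\pi(du)\,d\ell=\mathrm{const}\cdot G\,\mathcal L^\dagger(\chi m_t)\,dx\,dy .$$
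So $\Sigma\in L^1(\pi\otimes d\ell)$ by (5). The function $v$ is smooth, vanishes for $\ell\ge0$, and has compact support in each region $\{\ell\ge\ell_0\}$. Dynkin's formula gives
$$v(\ell,\cdot)=-\int_\ell^0Q_{\ell'-\ell}\,\Sigma(\ell',\cdot)\,d\ell'.$$
As $\ell\to-\infty$, this converges in $L^1(\pi)$ to the constant $\Theta_t:=-\iint\Sigma\,d\pi\,d\ell$. By Koebe's theorem $\log m_t$ is Lipschitz for the hyperbolic metric, so the convergence is locally uniform in $u$. Since $H$ is homogeneous of degree $1/4$, this is the asserted limit. Monotonicity of $\Theta$ is clear, and continuity follows from (5) by dominated convergence. ∎

**Lemma 5.** *Suppose $\zeta^h_s$ is $\mathcal F_{s+Nh^2}$-measurable and $\int_0^t\mathbb E(\zeta_s^h)^2ds\to0$ as $h\to0$. Then $h^{-1}\int_0^t(\zeta^h_s-\mathbb E[\zeta^h_s|\mathcal F_s])\,ds\to0$ in $L^2$.*

*Proof.* The integrands at times more than $Nh^2$ apart are orthogonal. So the second moment is at most $2N\int_0^t\mathbb E(\zeta^h_s)^2ds$. ∎

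Let $\mathcal S$ be the compact space of univalent $\psi$ on $\mathbb H$ with $\psi(i)=0$ and $\psi'(i)=1$. For any univalent $\psi$, put $\bar\psi=(\psi-\psi(i))/\psi'(i)\in\mathcal S$. Write $\xi_u^\omega$ for the map $f_u$ with driving function $\omega$, and let $W^{s,h}_u=(W_{s+h^2u}-W_s)/h$. Then
$$\psi_{s+uh^2,h}=\psi_{s,h}\circ\xi_u^{\omega}\quad\text{for }\omega=W^{s,h}.\tag{7}$$

A **local functional** is a Borel function $\Phi(\psi,\omega)$ on $\mathcal S\times C[0,N]$, for some $N$, with two properties. It is bounded by a polynomial in $\|\omega\|_\infty$. For almost every $\omega$ under the law of $\sqrt6B$, it is continuous at $(\psi,\omega)$ for all $\psi$. Put
$$\bar\Phi(\psi)=\mathbb E\,\Phi(\psi,\sqrt6B),\qquad I_t^h(\Phi)=h^{-1}\int_0^t\rho_s(h)^{3/4}\,\Phi(\bar\psi_{s,h},W^{s,h})\,ds .$$

**Proposition 6.** *For each local functional $\Phi$ there is a constant $\mathsf m(\Phi)\ge\min\bar\Phi$, depending only on $\Phi$, such that $I^h_t(\Phi)\to\mathsf m(\Phi)\Theta_t$ in probability for every admissible $W$.*

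*Proof.* **Step 1: $I_t^h(\Phi)-I_t^h(\bar\Phi)\to0$.** We may stop $A$ at a localizing time $T$ and integrate only over $s<T$. Then $W^{s,h}$ is within $Ch^{2\alpha-1}$ of a copy of $\sqrt6B$ independent of $\mathcal F_s$. By compactness of $\mathcal S$ and dominated convergence, $\bar\Phi$ is continuous and
$$\mathbb E[\Phi(\bar\psi_{s,h},W^{s,h})|\mathcal F_s]=\bar\Phi(\bar\psi_{s,h})+o(1),$$
with a deterministic bound on the error. Its contribution vanishes by Lemma 2(c). Lemma 5 removes the conditional expectation, since $\rho_s(h)$ is bounded and tends to $0$.

**Step 2.** We may now assume that $\Phi=\Phi(\psi)$ is continuous. Fix $N$, and put $\xi=\xi_N^\omega$ and $\varkappa=|\xi'(i)|/\operatorname{Im}\xi(i)\le1$. For bounded continuous $b(\omega)$, let
$$\Phi_b(\psi,\omega)=|(\psi\circ\xi)'(i)|^{3/4}\,b(\omega).$$
We have $1\le\operatorname{Im}\xi(i)\le\sqrt{1+4N}$ and $|\xi(i)|\le C_N(1+\|\omega\|_\infty)$. So $\Phi_b$ is a local functional by Koebe's theorem. Step 1, Proposition 4 and dominated convergence give
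$$I_t^h(\Phi_b)\to\Theta_t\,\mathbb E^\dagger b,\qquad \mathbb E^\dagger b:=\mathbb E\big[|\xi'(i)|^{3/4}H(\xi(i))\,b\big],$$
where $\omega=\sqrt6B$ in the last expectation.

When $\varkappa$ is small, every univalent $\psi$ is nearly affine at scale $|\xi'(i)|$ around $\xi(i)$. Hence $|\Phi(\overline{\psi\circ\xi})-\Phi(\bar\xi)|\le e(\varkappa)$ for a continuous function $e$ with $e(0)=0$, depending only on $\Phi$. Shifting time by $Nh^2$ and using (7),
$$|I^h_t(\Phi)-I^h_t(\Phi_{b_1})|\le I^h_t(\Phi_{b_2})+o(1),\qquad b_1=\Phi(\bar\xi),\quad b_2=e(\varkappa).$$
It suffices to show that $\mathbb E^\dagger$ has total mass $1$ and that $\mathbb E^\dagger e(\varkappa)\to0$ as $N\to\infty$. Then any limit point of $\mathbb E^\dagger\Phi(\bar\xi)$ serves as $\mathsf m(\Phi)$.

The map $\xi$ has the law of the reverse flow $d\zeta=-2\,dt/\zeta+\sqrt6\,dB$ at time $N$ [RS]. By (6), $|\zeta_t'(i)|^{3/4}H(\zeta_t(i))$ is a local martingale starting from $1$. It is a martingale because $\partial_x\log H$ is bounded on $\{y\ge1\}$.

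Under the weighted law, write $\zeta_t(i)=e^\ell(u+i)$. By (6), $u$ is the $\mathcal P$-diffusion in the time $\ell$. It does not explode and $dt=\frac12e^{2\ell}(1+u^2)d\ell$, so $\ell\to\infty$. By recurrence,
$$\varkappa=\exp\Big(-2\int\frac{d\ell}{1+u^2}\Big)\to0.\qquad∎$$

We will use the following elementary remark.

$(\ast)$ Suppose $m_n$ are constants and $m_n\Theta_t\to Y$ in probability. Then either $m_n$ converges or $\Theta_t=Y=0$ a.s. In both cases $Y=m\Theta_t$, where $m=\lim m_n$ if this limit exists in $\mathbb R$, and $m=1$ otherwise.

**Proof of Theorem A.** Only the last assertion remains. Put $\delta=h^2$ and
$$\Phi_\varepsilon(\psi,\omega)=|\psi(\xi_1^\omega(i\varepsilon))-\psi(i\varepsilon)|^{3/4}.$$
By (7), $I^h_t(\Phi_\varepsilon)$ is the averaged Riemann sum with $\gamma_s$ replaced by $F_s(i\varepsilon h)$. Koebe's theorem gives
$$|\gamma_s-F_s(i\varepsilon h)|^{3/4}\le C\sum_{j\ge0}\rho_s(2^{-j}\varepsilon h)^{3/4}.$$
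Since $\int_0^t\rho_s(y)^{3/4}ds=y\Theta_t^y$, the replacement costs at most $C\varepsilon\sup_{y\le h}\Theta^y_{t+1}$.

By Proposition 6 and $(\ast)$, the averaged Riemann sums converge to $c_1\Theta_t$ for an absolute constant $c_1$. To see that $c_1>0$, note that $\xi_1(i\varepsilon)$ converges to the time-one tip of SLE$_6$, whose law charges two disjoint compact discs in $\mathbb H$. The images of these discs are uniformly separated over $\psi\in\mathcal S$. Hence $\liminf_{\varepsilon\to0}\min\bar\Phi_\varepsilon>0$. ∎

## 4. Pathwise uniqueness

**Proposition 7.** *Two admissible solutions $W^0,W^1$ of (1), with the same filtration and the same $B$, coincide.*

*Proof.* Put $\Delta=W^1-W^0$ and $W^\theta=W^0+\theta\Delta$ for $\theta\in[0,1]$. These processes are admissible and have common localizing times $T$. By Lemma 3, $\int_0^1\sup_{s\le T}\mathcal A_s^\theta\,d\theta<\infty$ a.s. After further stopping, we may assume that $\int_0^1\mathcal A_s^\theta\,d\theta\le L'$ for $s<T$.

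Write $f_{s,t}=f_s^{-1}\circ f_t$, suppressing $\theta$. The path $\zeta_s=f_{s,t}(w)$ solves $d\zeta_s=2\,ds/\zeta_s-dW_s^\theta$ with $\zeta_t=w$. Differentiating in $\theta$ and solving the resulting linear equation gives
$$\partial_\theta F_t(w)=\int_0^tF_s'(f_{s,t}(w))\,d\Delta_s .$$
Differentiating in $w$,
$$\partial_\theta\log F_t'(w)=\int_0^t\frac{F_s''}{F_s'}(f_{s,t}(w))\,d\Delta_s .$$

Suppose $\Delta=0$ on $[0,a\wedge T]$ for a constant $a\geq 0$, and let $b=(a+t_0)\wedge T$. By Koebe's theorem and Fubini's theorem, the total variation of $\Theta^h(W^1)-\Theta^h(W^0)$ on $[0,b]$ is at most
$$C\int_{a\wedge T}^b\Xi_s\,d|\Delta|_s,\qquad \Xi_s=\int_0^1d\theta\;h^{-1/4}\int_s^b\frac{J_t(ih)}{\operatorname{Im}f_{s,t}(ih)}\,dt.\tag{8}$$

Fix $r\le1$, and let $\mathsf B=\{|w-ih|<h/2\}$. Choose a deterministic $t_0>0$ such that $f_{s,t}(\mathsf B)\subset D_r$ whenever $t\le T$, $0\le t-s\le t_0$ and $h$ is small. By the Koebe and Harnack inequalities, followed by a change of variables,
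$$\frac{J_t(ih)}{\operatorname{Im}f_{s,t}(ih)}\le\frac C{h^2}\int_{\mathsf B}\frac{J_t}{\operatorname{Im}f_{s,t}}=\frac C{h^2}\int_{D_r}\frac{J_s}{y}\,|(f_{s,t}^{-1})'|^{5/4}\,\mathbf 1\{f_{s,t}^{-1}\in\mathsf B\}.$$

Let $\sigma\ge a$ be a stopping time. Apply Lemma 2(b) to the process shifted by $\sigma$, conditionally on $\mathcal F_\sigma$, and then use (4). On $\{\sigma<b\}$ this gives
$$\mathbb E[\Xi_\sigma|\mathcal F_\sigma]\le C\int_0^1d\theta\int_{D_r}J_\sigma\,\frac Gy\le C(L')^{3/8}r^{1/224}.$$
Apply this at the times when $|\Delta|$ first reaches each positive level. It follows that the first expression in (8) has mean at most $C(L')^{3/8}r^{1/224}\,\mathbb E|\Delta|_b$.

Now $\Delta=\mu c_1(\Theta(W^1)-\Theta(W^0))$. Lower semicontinuity of total variation and Fatou's lemma yield
$$\mathbb E|\Delta|_b\le C|\mu|(L')^{3/8}r^{1/224}\,\mathbb E|\Delta|_b .$$
The expectation is finite, so it vanishes if $r$ is small. Since $r$ and $t_0$ do not depend on $a$, finitely many repetitions give $\Delta=0$ on $[0,T]$. ∎

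## 5. Linear response in rough domains

From now on $\lambda>0$. The case $\lambda<0$ follows by reflection and exchange of colours.

Fix a bounded set $\Lambda$. Call a product measure **near-critical** if its parameters lie in $[\frac12,p_\eta]$ and equal $\frac12$ outside $\Lambda$. Constants may depend on $\Lambda$ and $\lambda$. We use the following known facts.

**(P1)** The RSW bounds hold for both colours at all scales, uniformly over near-critical measures [K, N].

**(P2)** $r(\eta)\asymp\eta^{3/4}$. Under any near-critical measure, the probability of four alternating arms between radii $a$ and $b$, with $\eta\le a<b\le C$, is at most $C'(a/b)^{5/4}$. This follows from the sharp critical asymptotics [DGLZ], quasi-multiplicativity and Kesten's stability theorem [K, N].

**(P3)** Critical crossing probabilities of piecewise smooth quads converge to Cardy's formula [S]. For a crossing from $(x_-,0)$ to $(x_+,\infty)$ in $\mathbb H$, the formula is $\mathsf C(-x_-/(x_+-x_-))$, where $\mathsf C(0)=0$, $\mathsf C(1)=1$ and $\mathsf C'(u)\propto(u(1-u))^{-2/3}$.

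**(P4)** For a piecewise smooth quad at criticality, $r(\eta)$ times the counting measure of the pivotal sites converges in law. The limit is conformally covariant with exponent $3/4$ [GPS13, Theorems 1.1 and 1.2]. By (P2) the second moments are bounded on compact subsets of the interior, so the mean measures also converge vaguely there.

A sequence of quads **converges** if its uniformizing maps $\psi_\eta$, defined on rectangles tending to a rectangle $\mathcal R$, converge locally uniformly to a univalent $\psi$. Let $E_\eta$ be the open crossing event. No regularity of $\partial\psi(\mathcal R)$ is assumed.

**Lemma 8.** *Let $K$ be a compact subset of the open rectangle $\mathcal R$. Consider product measures that are near-critical outside $\psi(K)$ and arbitrary on $\psi(K)$. Let $\mathcal R'\Subset\mathcal R$ be a rectangle whose sides are within $\varepsilon$ of those of $\mathcal R$, and let $E_\eta'$ be the crossing event of $\psi(\mathcal R')$. Then*
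$$\limsup_{\eta\to0}\mathbb P(E_\eta\triangle E_\eta')\le\delta(\varepsilon),$$
*where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$, and $\delta$ does not depend on $\psi$.*

*Proof.* We run the standard lowest-crossing argument, as in [SS], in conformal coordinates.

We first prove a one-arm bound. Take an annulus of radii $a<b$ centred on the boundary of the rectangle, with $b$ small enough to avoid $K$. Consider the $\psi_\eta$-image of its part in the rectangle. Let $d$ be the infimum of the diameters of paths crossing this image, and let $l$ be the infimum of the lengths of the images of the concentric arcs.

Test the extremal length of these arcs with the Euclidean metric on the $d$-neighbourhood of a crossing of diameter at most $2d$. This gives $\min(l,d)^2\le Cd^2/\log(b/a)$. By Beurling's estimate, $d$ is bounded below as $\eta\to0$. For large $b/a$, every crossing therefore traverses one fixed Euclidean annulus whose ratio of radii is at least $c\sqrt{\log(b/a)}$. By (P1), the limsup of the probability of a monochromatic crossing tends to $0$ as $b/a\to\infty$, uniformly in the centre and in $\psi$.

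Now move the sides one at a time. Suppose two rectangles differ only in their right sides, and the shorter is crossed but the longer is not. Let $z$ be the right endpoint of the lowest open crossing of the shorter one.

- If $z$ is within $\sqrt\varepsilon$ of the top, this crossing traverses an annulus of radii $C\sqrt\varepsilon$ and $c$ around the corner.
- Otherwise, a closed path joins the top to the horizontal segment between $z$ and the right side. It runs through the region left unexamined by the lowest crossing, and traverses an annulus of radii $C\varepsilon$ and $c\sqrt\varepsilon$.

Both probabilities are small by the one-arm bound. The left side is symmetric, and the other two sides follow by duality. Finally, $E'_\eta$ is sandwiched between the crossing events of the $\psi_\eta$-images of two rectangles arbitrarily close to $\mathcal R'$. ∎

Two consequences will be used. Cardy's formula holds for every converging sequence of quads. Also, the bias outside a neighbourhood of $\psi(\overline{\mathcal R'})$ affects $\mathbb P(E_\eta)$ by at most $2\delta(\varepsilon)+o(1)$.

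Fix $R\ge10^4$. We now uniformize converging quads by $\mathbb H$, with limiting marked points $x_-,0,x_+,\infty$, where $\pm x_\pm\in[R/2,2R]$. Assume $\psi(D_{2R})\subset\Lambda$. Constants may depend on $R$.

**Lemma 9.** *Let $w$ range over a compact subset of $D_R$, and let $v$ be the hexagon at $\psi_\eta(w)$. For small $\eta$ and every near-critical measure,*
$$\mathbb P(v\text{ is pivotal for }E_\eta)\le C\Big(\frac\eta{y|\psi'(w)|}\Big)^{5/4}y^{13/20}.$$
*The constant does not depend on $\psi$ or on the compact set.*

*Proof.* A pivotal site has four alternating arms in a disc of radius $cy|\psi'(w)|$. By (P2) this gives the first factor.

Opposite sides of the quad are at distance at least $R/2$ in $\mathbb H$. So an open arm and a closed arm both cross the image of each half-annulus
$$\{w'\in\mathbb H:\ 4yM^j<|w'-x|<2yM^{j+1}\},\qquad j\ge0,$$
whose outer radius is at most $1$. Here $M$ is a large constant. For small $\eta$ these events are independent of each other and of the four-arm event.

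By Cardy's formula, the critical probability of a crossing of a given colour is at most $CM^{-1/3}+o(1)$. Suppose the $\psi$-image of the half-annulus has area $\mathsf a$. By Lemma 8, applied to this half-annulus, the bias near its boundary changes the probability by at most $2\delta(\varepsilon)+o(1)$. By Russo's formula, (P2) and Koebe's theorem, the remaining bias changes it by at most $C_{M,\varepsilon}\mathsf a^{3/8}$.

Choose $M$, then $\varepsilon$, then $\mathsf a_0$, so that the total is at most $M^{-13/40}$ whenever $\mathsf a\le\mathsf a_0$. This is possible since $13/40<1/3$. By the Harris inequality, both colours then cross with probability at most $M^{-13/20}$.

The images are disjoint and lie in $\Lambda$, so only boundedly many have area above $\mathsf a_0$. Multiplying over the others gives the factor $Cy^{13/20}$. Finitely many choices of half-annuli serve all $w$ in the compact set, so the bound is uniform. ∎

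The exponent $13/20$ matters because it exceeds $5/8$. Indeed, summing the bound over sites with weight $r(\eta)$ produces the density $C|\psi'|^{3/4}y^{-3/5}$. For $O\subset D_R$ and $\varepsilon>0$, Hölder's inequality gives
$$\int_{O\cap\{y<\varepsilon\}}|\psi'|^{3/4}y^{-3/5}\le C\,\varepsilon^{1/40}\,\big(\operatorname{Area}\psi(O)\big)^{3/8}.\tag{9}$$

For a set $S$ of hexagons in $\Lambda$, let $\mathbb P^S$ have parameter $p_\eta$ on $S$ and $\frac12$ elsewhere. Write $S_\eta\to O$ if the indicator of $\psi_\eta^{-1}(S_\eta)$ converges almost everywhere to that of $O$.

**Lemma 10.** *(i) If $S_\eta\subset S'_\eta$, $S_\eta\to O$ and $S'_\eta\to O'\subset D_R$, then*
$$\limsup_{\eta\to0}\big(\mathbb P^{S'_\eta}(E_\eta)-\mathbb P^{S_\eta}(E_\eta)\big)\le C\int_{O'\setminus O}|\psi'|^{3/4}y^{-3/5}.$$

*(ii) There are functions $0\le\mathcal G_{\mathbf x}\le Cy^{-3/5}$ on $D_R$, depending only on $\mathbf x=(x_-,x_+)$ and vaguely continuous in $\mathbf x$, with the following property. If $S_\eta\to O\subset D_R$ and $\mathsf a\ge\operatorname{Area}\psi(O)+|\psi'(i)|^2$, then for every $\varepsilon>0$,*
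$$\limsup_{\eta\to0}\Big|\mathbb P^{S_\eta}(E_\eta)-\mathbb P^{\emptyset}(E_\eta)-\lambda\int_O|\psi'|^{3/4}\mathcal G_{\mathbf x}\Big|\le C\varepsilon^{1/40}\mathsf a^{3/8}+C_\varepsilon\mathsf a^{3/4}.$$
*In particular, the error is $o(\mathsf a^{3/8})$ as $\mathsf a\to0$, uniformly in $\psi$, $O$ and $\mathbf x$.*

*Proof.* (i) By Lemma 8 we may remove the bias outside the image of a large compact set, at an arbitrarily small cost. Then apply Russo's formula and Lemma 9 along the linear interpolation between the two measures.

(ii) We first construct $\mathcal G$, using rectangle coordinates. Let $v$ lie in the image of a fixed compact set. Suppose $v$ is pivotal for exactly one of $E_\eta$ and $E_\eta'$. Then it has four arms in a fixed interior disc, and the two events disagree for one of the two states of $v$. Condition on the colours in that disc and apply Lemma 8. The probability is at most $C_\psi\eta^{5/4}(\delta(\varepsilon)+o(1))$.

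So on compact sets, the normalized mean pivotal measures of $E_\eta$ and $E'_\eta$ differ by $O(\delta(\varepsilon))$ in the limit. By (P4), the pullback of the second converges to $|\psi'|^{3/4}n_{\mathcal R'}$, where $n_{\mathcal R'}$ is the limiting mean pivotal measure of the rectangle $\mathcal R'$.

The case $\psi=\mathrm{id}$ shows that $n_{\mathcal R}$ is vaguely continuous in $\mathcal R$. Hence the pullback of the first measure converges vaguely to $|\psi'|^{3/4}n_{\mathcal R}$. In half-plane coordinates, write this limit as $|\psi'|^{3/4}\mathcal G_{\mathbf x}\,dx\,dy$. The density exists and obeys the stated bound by Lemma 9.

Next remove the bias on $\{y<\varepsilon\}$. By (i) and (9), this changes both the probability and the integral by at most $C\varepsilon^{1/40}\mathsf a^{3/8}$. Expand the remaining probability by Taylor's formula in the site parameters. The linear term converges to $\lambda\int_{O\cap\{y\ge\varepsilon\}}|\psi'|^{3/4}\mathcal G_{\mathbf x}$, since the discrete densities are locally bounded and converge vaguely.

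Put $\rho=|\psi'(i)|$. The remaining biased sites lie in a set of diameter at most $C_\varepsilon\rho$, at distance at least $c_\varepsilon\rho$ from the boundary. Suppose the mixed difference of $\mathbf 1_{E_\eta}$ in two such sites at distance $d$ is nonzero. Then each site has four arms to distance $\min(d/3,c_\varepsilon\rho)$. If $2d<c_\varepsilon\rho$, there are also four arms from radius $2d$ to radius $c_\varepsilon\rho$. By (P2), the Taylor remainder is at most
$$C_\varepsilon\,\eta^{3/2}\sum_{v\ne v'}\Big(\frac\eta{|v-v'|}\Big)^{5/2}\Big(\frac{|v-v'|}\rho\Big)^{5/4}\le C_\varepsilon\rho^{3/2}\le C_\varepsilon\mathsf a^{3/4}.\qquad∎$$

## 6. Identification of the scaling limit

By (P1), the exploration paths satisfy the crossing condition of Kemppainen and Smirnov. Hence the curves, parametrized by capacity, are tight jointly with their driving functions. Every subsequential limit is a curve $\gamma$ generating the Loewner chain of the limiting driving function $W$ [KS, Theorem 1.5 and Corollary 1.7].

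For $\Omega=\mathbb H$, apply this with the bias removed outside $D_n$. The capacity at the exit from $D_{n-1}$ tends to infinity in probability as $n\to\infty$, uniformly in small $\eta$. Indeed, fix any height. By RSW and independence, with high probability an open path from $[-n/2,0]$ and a closed path from $[0,n/2]$ reach that height inside $D_{n-1}$, and the curve cannot cross them.

Fix a subsequential limit, with its usual filtration $(\mathcal F_t)$. Let $T_L=\inf\{t:t+|W_t|\ge L\}$.

### Step 1. $W=\sqrt6B+A$ with $A$ nondecreasing

Fix $s\ge0$ and $a_-<0<a_+$. Let $V^\pm$ solve $dV^\pm=2\,dt/V^\pm-dW$ with $V^\pm_s=a_\pm$. Until $V^+$ or $V^-$ hits $0$, put
$$X_t=\mathsf C\big(-V_t^-/(V_t^+-V_t^-)\big).$$

On the lattice, stop the exploration at capacity time $s$, and take the component of unexplored hexagons containing the image of $i$. Mark its boundary at the points corresponding to $a_-,0,a_+,\infty$. Let $E$ be the event of an open crossing from $(a_-,0)$ to $(a_+,\infty)$. Given the exploration up to a later time $t$, before $a_\pm$ are disconnected, $E$ is the crossing event of the corresponding quad at time $t$.

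By Beurling's estimate, hexagons have uniformly small diameter in disc coordinates. So, in a Skorokhod coupling, these quads converge to the quad $F_t(\mathbb H)$ marked at $V_t^-,0,V_t^+,\infty$.

For a set $S$ of hexagons chosen at time $s$, let $N_t^S$ be the $\mathbb P^S$-probability of $E$ given the colours revealed by time $t$. The event $E$ is increasing, and each newly revealed hexagon is open with probability $p_\eta$. Therefore:
$$N^S\text{ is a submartingale, and a martingale while only hexagons of }S\text{ are revealed.}\tag{10}$$

We have $N_t^\emptyset\to X_t$ by Cardy's formula for converging quads. Bounded convergence shows that $X$ is a local submartingale. Take $s=0$ and $a_\pm=\pm n$, and solve for $W$ in terms of $X$ and $g_t(\pm n)$. This shows that $W$ is a continuous semimartingale. Let $A$ be its finite variation part.

For general $s$ and $a_\pm$, Itô's formula gives the drift of $X$ as
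$$\partial_WX\Big[dA+\frac13\Big(\frac1{V^+}+\frac1{V^-}\Big)\big(d\langle W\rangle-6\,dt\big)\Big],\qquad \partial_WX>0.$$
The bracket is a nonnegative measure, simultaneously for all rational $s,a_\pm$. At any given positive time, these parameters can be chosen to make $1/V^++1/V^-$ arbitrarily large, of either sign. Taking densities with respect to $d|A|+d\langle W\rangle+dt$, we conclude that $d\langle W\rangle=6\,dt$ and $dA\ge0$. Lévy's theorem completes the step.

### Step 2. The drift over a short interval

Fix $R\ge10^4$ and $h\le1$. Take $a_\pm=\pm Rh$ and
$$\sigma=\sigma(s,h)=(s+h^2)\wedge\inf\{t>s:|W_t-W_s|=\sqrt R\,h\}.$$
On $[s,\sigma]$ we have $V^\pm/h=\pm R+O(\sqrt R)$. Therefore $\partial_WX\asymp1/(Rh)$, and
$$\partial_WX=\frac{\mathsf C'(1/2)}{2Rh}\big(1+O(R^{-1/2})\big).\tag{11}$$

Write $\psi=\psi_{s,h}$ and $\rho=\rho_s(h)$, and work on $\{s<T_L\}$. Then $\psi(D_{3R})$ lies in a fixed bounded set. Let $O'=D_{R/2}$ and $O=O'\cap\{y>\varepsilon\}$, and let $S'$ and $S$ be the corresponding sets of hexagons.

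Up to time $\sigma$ the rescaled hull stays in $\overline D_{4\sqrt R}$, so only hexagons of $S'$ are revealed. By (10) and $N^S\le N^{S'}$, on the lattice,
$$0\le\mathbb E[N_\sigma^S-N_s^S\,|\,\mathcal F_s]\le N_s^{S'}-N_s^S.\tag{12}$$
The same holds with $S$ replaced by $\emptyset$.

We pass to the limit in (12) using Lemma 10, testing against bounded continuous functions of the past. This requires $\sigma$ to be almost surely a continuous function of $W$. For each $s$, that holds for all but countably many $h$. Once $W$ is known to be admissible, it holds for all $h$ by the law of the iterated logarithm.

With $S=\emptyset$ we obtain
$$\mathbb E[X_\sigma-X_s|\mathcal F_s]\le C\int_{D_R}|\psi'|^{3/4}y^{-3/5}\le C\rho^{1/160}.\tag{13}$$
For the last inequality, split the integral at height $\rho^{1/4}$ when $\rho<1$. Use (9) below that height and $|\psi'|\le C\rho y^{-3}$ above it. When $\rho\ge1$, use (9) alone.

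For general $O$, define
$$\Phi_{R,\varepsilon}(\psi,\omega)=\int_O|\psi'|^{3/4}\mathcal G_{(-R,R)}-\int_{\xi^{-1}(O)}|(\psi\circ\xi)'|^{3/4}\,\mathcal G_{(\xi^{-1}(-R),\,\xi^{-1}(R))},$$
where $\xi=\xi^\omega_u$ at $u=1\wedge\inf\{u':|\omega_{u'}|=\sqrt R\}$. Note that $\xi^{-1}(O)\subset D_R$.

This is a bounded local functional. The part of the second integral near $\mathbb R$ is uniformly small by (9). The rest is continuous wherever the stopping time $u$ is, because $\mathcal G$ is locally bounded and vaguely continuous.

Apply Lemma 10(ii) at times $s$ and $\sigma$, with $\mathsf a=C_\varepsilon\rho^2$, and Lemma 10(i) to the right side of (12). This gives
$$\Big|\mathbb E\big[X_\sigma-X_s-\lambda\rho^{3/4}\Phi_{R,\varepsilon}(\bar\psi,W^{s,h})\,\big|\,\mathcal F_s\big]\Big|\le C\int_{D_R\cap\{y<\varepsilon\}}|\psi'|^{3/4}y^{-3/5}+\rho^{3/4}e_\varepsilon(\rho).\tag{14}$$
Here $C$ does not depend on $\varepsilon$, and $e_\varepsilon$ is a bounded deterministic function with $e_\varepsilon(0+)=0$.

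### Step 3. $W$ is admissible

Let $\tau$ be a stopping time and let $h\le\frac12$ be positive and $\mathcal F_\tau$-measurable. Put $\tau'=(\tau+h^2)\wedge\inf\{t>\tau:|W_t-W_\tau|=h\}$. Then
$$\mathbb E[A_{\tau'}-A_\tau|\mathcal F_\tau]\le C_L\,h\,\rho_\tau(h)^{1/160}\quad\text{on }\{\tau<T_L\}.\tag{15}$$
For deterministic $\tau$ and $h$, this follows from (11) and (13) with $R=10^4$. Rounding $h$ upwards handles exceptional and random values of $h$. Approximating $\tau$ from above and using Fatou's lemma handles stopping times.

We next note that $\rho_t(h)\to0$ as $h\to0$, locally uniformly in $t$. For $t\ge h^2$, the piece $\gamma[t-h^2,t]$ adds half-plane capacity $2h^2$. So it contains the $F_t$-image of a real interval that contains $0$ and has length at least $ch$. Beurling's estimate gives $\rho_t(h)\le C\operatorname{diam}\gamma[t-h^2,t]$. For $t\le h^2$, the Schwarz lemma gives $\rho_t(h)\le Ch$.

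Let $T$ be the first time at which $t+|W_t|+A_t\ge L$ or $\sup_{h\le r_0}\rho_t(h)\ge\varepsilon_1$. The small constant $\varepsilon_1=\varepsilon_1(L)$ is chosen below. These times tend to infinity as $r_0\to0$ and then $L\to\infty$.

We claim that Lemma 2(a) holds for $T$. Fix $z$, and cut time into successive intervals $[\tau,\tau']$ with $h=\min(|Z_\tau(z)|,r_0)/10$. On each interval, $|Z|$ and $U(Z)$ change by bounded factors. Recall that $\mathcal L_0U\le-U/(28|w|^2)$ and $|\partial_xU|\le U/(6|w|)$.

If $|Z_\tau|\ge r_0$, then $e^{-A/r_0}U(Z)$ has nonpositive drift on the interval. If $|Z_\tau|<r_0$ and $\tau<T$, then
$$\mathbb E[U(Z_{\tau'})-U(Z_\tau)|\mathcal F_\tau]\le U(Z_\tau)\,\mathbb E\Big[-c\,\frac{\tau'-\tau}{h^2}+C\,\frac{A_{\tau'}-A_\tau}h\,\Big|\,\mathcal F_\tau\Big].$$
For small $\varepsilon_1$, (15) makes the second term as small as we like. It also makes $\mathbb P(\tau'=\tau+h^2|\mathcal F_\tau)$ bounded below. So the right side is nonpositive.

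Thus $e^{-A/r_0}U(Z)$ is a supermartingale along the endpoints of the intervals, up to the first endpoint at or after $T$. Since $A\le L$ up to time $T$, the maximal inequality proves the claim.

By Lemma 3 and further stopping, we may now assume that $\rho_t(h)\le Ch^{1/168}$ for $t<T$. Then the right side of (15) is at most $C_1h^{1+\epsilon}$ on $\{\tau<T\}$, for an absolute $\epsilon>0$. Choose $\beta'<\beta''<\frac12$ with $\beta'(1+\epsilon)>\frac12$. Stop again so that $B$ has bounded $\beta''$-Hölder constant on $[0,T]$.

For small $\delta$, put $h=\delta^{\beta'}$ and $a=2C_1h^{1+\epsilon}$. Before $T$, and within time $\delta\le h^2$, the process $W$ cannot move by $h$ until $A$ has increased by $a$. By Markov's inequality, after any stopping time the conditional probability that $A_{\cdot\wedge T}$ increases by $a$ within time $\delta$ is at most $\frac12$. Iterating,
$$\mathbb P\big(A_{(s+\delta)\wedge T}-A_{s\wedge T}\ge ka\big)\le2^{-k}.$$
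Take $k=\lceil\log^2\delta\rceil$ and apply the Borel–Cantelli lemma over dyadic intervals. It follows that $A$ is locally $\alpha$-Hölder for every $\alpha<\beta'(1+\epsilon)$. So $W$ is admissible.

### Step 4. $A$ is a universal multiple of $\lambda\Theta$

Let $T\le T_L$ be localizing, and put $\zeta_s=\int_s^{\sigma}\partial_WX\,dA$. This is the terminal value of the compensator of a submartingale with values in $[0,1]$. Hence, on $\{s<T\}$,
$$\mathbb E[\zeta_s^2|\mathcal F_s]\le2\,\mathbb E[\zeta_s|\mathcal F_s]=2\,\mathbb E[X_\sigma-X_s|\mathcal F_s]\le C\rho_s(h)^{1/160}.$$
So Lemma 5 applies to $\zeta_s\mathbf 1_{s<T}$. It also applies to $\rho^{3/4}\Phi_{R,\varepsilon}\mathbf 1_{s<T}$.

Integrate (14) against $h^{-1}ds$ over $[0,t\wedge T]$. By Lemma 2(c), the first error term has mean at most $C\varepsilon^{1/15}$. The second tends to $0$ by (3) and Proposition 4. Apply Proposition 6, let $\varepsilon\to0$, and use $(\ast)$. We obtain
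$$Y_h:=\frac{2R}{\mathsf C'(1/2)}\,h^{-1}\int_0^t\zeta_s\,ds\longrightarrow\lambda\,c_R\,\Theta_t\quad\text{in probability},\tag{16}$$
where $c_R$ depends only on $R$.

By (11), $Y_h$ equals $1+O(R^{-1/2})$ times $h^{-2}\int_0^t(A_{\sigma(s,h)}-A_s)\,ds$. Let $o_h(u)$ be the oscillation of $W$ on $[(u-h^2)_+,u]$, divided by $h$. By Fubini's theorem,
$$\int_{h^2}^t\big(1-R^{-1/2}o_h(u)\big)\,dA_u\le h^{-2}\int_0^t(A_{\sigma(s,h)}-A_s)\,ds\le A_{t+h^2}.\tag{17}$$

To control the lower bound, we average over scales. There is an absolute constant $C$ such that, almost surely,
$$\limsup_{n\to\infty}\ \sup_{u\le t}\ \frac1n\sum_{k=1}^no_{2^{-k}}(u)\le C.\tag{18}$$
The contribution of $A$ vanishes because $\alpha>\frac12$. For $B$, replace $u$ by the nearest point $u'\in4^{-n}\mathbb Z$. Split time into the shells $4^{-j-1}\le|s-u'|\le4^{-j}$ for $0\le j<n$, and a central interval. The sum in (18) is then at most a constant times a sum of $O(n)$ independent rescaled Brownian oscillations, which have uniformly bounded exponential moments. Chernoff's bound, a union bound over $u'$ and the Borel–Cantelli lemma give (18).

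Average (16) and (17) over $h=2^{-1},\dots,2^{-n}$. The averages of $Y_h$ have the same limit in probability, since $0\le Y_h\le CA_{t+1}$. We get
$$|A_t-\lambda c_R\Theta_t|\le CR^{-1/2}A_t .$$
Letting $R\to\infty$ and using $(\ast)$ gives $A=c_2\lambda\Theta$. The constant $c_2$ is determined by the numbers $\mathsf m(\Phi_{R,\varepsilon})$. So it does not depend on $\lambda$, on $\Omega$, or on the subsequence.

Finally, take $\Omega=\mathbb H$. Since $\lambda>0$, open crossing probabilities tend to $1$ at large scales [K, N]. So the curve leaves $D_n$ through the right half of the semicircle with probability tending to $1$ as $n\to\infty$. It is therefore not SLE$_6$. Hence $A\not\equiv0$ and $c_2>0$.

### Proof of Theorems B and C

Put $c=c_2/c_1$. We have shown that every subsequential limit is an admissible solution of (1) with $\mu=c\lambda$. This gives weak existence for $\mu\ne0$, and the case $\mu=0$ is trivial.

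Proposition 7 gives pathwise uniqueness. The functional $\Theta$ is a non-anticipating Borel function of $W$, and admissibility is a property of the joint law of $(W,B)$. So the Yamada–Watanabe theorem, in the general form of [Ku], gives uniqueness in law and a solution adapted to $B$. This proves Theorem B.

All subsequential limits therefore have the same law, which proves Theorem C. ∎
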